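# Almost nonnegative Ricci curvature and the splitting of projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a gap version of the structure theorem for Kähler manifolds with semipositive Ricci curvature. Let $X$ be a projective $n$-fold with a Hodge metric satisfying $\mathrm{Ricci}\cdot\mathrm{diam}^2\ge-\varepsilon$, where $\varepsilon>0$ depends only on $n$ and on the rational quotient $Y$ of $X$. If $Y$ is $K$-trivial and satisfies the Morrison–Kawamata cone conjecture, the universal cover of $X$ is a product of $\mathbb C^q$, of Ricci flat manifolds and of a rationally connected manifold. This applies in every dimension when $Y$ is an abelian variety, a surface, or a hyperkähler manifold of known type. For an arbitrary $K$-trivial $Y$, the same holds under a bound on the horizontal degree of the metric. No bound is assumed on the volume, the sectional curvature or the total degree.

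**Keywords.** Ricci curvature, diameter, $\alpha$-invariant, rational quotient, Albanese map, Fano type fibration, bounded family, cone conjecture

**MSC classification 2020.** 14J32, 14M22, 32J27, 53C55

## 1. Main results

We study the stability of the structure theorem of Campana, Demailly and Peternell [CDP15, Theorem 1.4]. That theorem splits the universal cover of a compact Kähler manifold with $\mathrm{Ricci}\ge0$ into flat, Calabi–Yau, symplectic and rationally connected factors. Its holomorphic part is now known whenever $-K_X$ is nef. This is due to Cao and Höring [CH19] for projective manifolds, to Matsumura and Wang [MW25] for klt pairs, and to Matsumura, Wang, Wu and Zhang [MWWZ25] for Kähler generalized pairs.

Nefness means that a *fixed* Kähler class contains, for *every* $\varepsilon>0$, a metric with $\mathrm{Ricci}\ge-\varepsilon$. We consider instead Gromov's condition
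$$\mathrm{Ricci}(\omega)\ \ge\ -\varepsilon\,\mathrm{diam}(X,\omega)^{-2}\,\omega$$
for a single $\varepsilon$. Even when it can be met for all $\varepsilon$, it does not formally imply nefness, because the normalized Kähler classes may go to infinity. For small $\varepsilon$ it forces $\pi_1(X)$ to be almost nilpotent [KW11]. In the Riemannian category it gives a fibration over a torus of dimension $b_1$ when the sectional curvature is bounded below [Yam91], but not in general [And92].

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalize the Ricci form so that it represents $c_1(X)$. A Hodge metric is a Kähler metric with rational class. Tian's invariant $\alpha(\omega)$ is the supremum of the numbers $a$ such that $\int_Xe^{-au}\omega^n$ is bounded over all $\omega$-psh functions with $\sup u=0$. It depends only on the class of $\omega$.

A *$K$-trivial variety* is a $\mathbb Q$-factorial terminal projective variety $Y$ with $K_Y\sim_{\mathbb Q}0$. It has the *cone property* if there are finitely many prime divisors $D_j$ such that every effective divisor, after a birational automorphism of $Y$, is numerically a nonnegative combination of the $D_j$.

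Let $H$ be ample on $Y$, and let $\varphi:X\to Y$ be a fibration with $\dim X=n$ and $\dim Y=p>0$. The *horizontal degree* of an ample class $A$ on $X$ is
$$h(A)=\frac{A^{n-p+1}\cdot\varphi^*H^{p-1}}{A^{n-p}\cdot\varphi^*H^{p}}.$$
A *flat bundle* with fiber $Z$ over a manifold $S$ is a quotient $(\widetilde S\times Z)/\pi_1(S)$ by a diagonal action.

Our first result is algebraic. In it, $-K_X$ is only nef up to an error $A$, whose size is measured by $1/\alpha(A)$.

**1.1. Criterion for local constancy.** *Let $Y$ be a $K$-trivial variety, $H$ an ample divisor on $Y$ and $n$ an integer. There is a number $N$ with the following property. Let $X$ be a projective $n$-dimensional manifold with rational quotient $\varphi:X\dashrightarrow Y$, and let $A$ be an ample $\mathbb Q$-divisor such that*
$$A-K_X\ \text{is ample},\qquad \alpha(A)\ge N.$$
*Assume either that*

*(i) $Y$ has the cone property, or that*

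*(ii) $\varphi$ is holomorphic and $h(A)\le1/N$.*

*Then $-K_X$ is pseudoeffective, and a finite étale cover of $X$ is a flat bundle with rationally connected fiber over a projective manifold with $c_1=0$.*

**1.2. Remark.** The cone property is expected to hold for every $K$-trivial variety. It is a weak form of the effective cone conjecture, which is equivalent to the movable cone conjecture of Morrison and Kawamata in the presence of good minimal models [GLSW24]. It is known in the following cases:

- in dimension at most $2$;
- for abelian varieties [PS12];
- for hyperkähler manifolds of the known deformation types ([Mar11], [GLSW24]);
- when finitely many divisors span the effective cone, for instance in Picard number one.

It passes to products with at most one irregular factor.

The criterion leads to the following extension of the holomorphic part of [CDP15, Theorem 1.4].

**1.3. Structure theorem.** *Given $Y$, $H$ and $n$ as above, there is $\varepsilon>0$ with the following property. Let $X$ be a projective $n$-dimensional manifold with rational quotient $\varphi:X\dashrightarrow Y$. Let $\omega$ be a Hodge metric on $X$ and $\kappa\ge0$ a number such that*
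$$\mathrm{Ricci}(\omega)\ge-\kappa\,\omega,\qquad \kappa\cdot\mathrm{diam}(X,\omega)^2\le\varepsilon .$$
*Assume that $Y$ has the cone property, or else that $\varphi$ is holomorphic and $\kappa\,h(\omega)\le\varepsilon$. Then:*

*(a) The universal cover splits holomorphically as*
$$\widetilde X\simeq\mathbb C^q\times\prod Y_j\times\prod S_k\times Z,$$
*where the $Y_j$ are simply connected Calabi–Yau manifolds, the $S_k$ are irreducible holomorphic symplectic manifolds, and $Z$ is rationally connected.*

*(b) Some finite étale cover $\widehat X$ is a flat bundle with fiber $Z$ over $\mathrm{Alb}(\widehat X)\times\prod Y_j\times\prod S_k$. Its Albanese map is locally trivial, with fiber $\prod Y_j\times\prod S_k\times Z$.*

*(c) We have $\pi_1(\widehat X)\simeq\mathbb Z^{2q}$, and $-K_X$ is pseudoeffective.*

**1.4. Corollary.** *Let $X$ be a projective manifold which carries, for every $\varepsilon>0$, a Hodge metric with $\mathrm{Ricci}\cdot\mathrm{diam}^2\ge-\varepsilon$. Then its rational quotient has a $K$-trivial model $Y$, and 1.3 (a), (b), (c) hold if $Y$ has the cone property. They hold unconditionally if $\dim Y\le2$, or if $Y$ is a finite étale quotient of a product of an abelian variety and of simply connected manifolds listed in 1.2.*

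The curvature hypothesis enters only through an auxiliary estimate, which we derive from the convexity of the K-energy.

**1.5. Estimate of the $\alpha$-invariant.** *There is $c_n>0$ such that every compact Kähler $n$-fold of diameter $D$ with $\mathrm{Ricci}(\omega)\ge-c_nD^{-2}\omega$ satisfies $\alpha(\omega)\ge c_nD^{-2}$.*

Most of the work lies in Criterion 1.1. We factor $\varphi$ into Fano type fibrations and bound them one after the other, following the boundedness proofs of Birkar [Bir23] and Birkar–Di Cerbo–Svaldi [BDS24]. The additional difficulty is to show that the error $A$ has small degree on each bounded model. For this we use the hard Lefschetz theorem of [DPS01], with a determinant argument from [DPS01] and [LP18]. In a bounded family the error can then be sent to zero at the generic point, where the direct image method of [CH19] and [CCM21] applies.

**1.6. Remark.** An isometric splitting cannot be expected, since the hypothesis is stable under small perturbations of the metric. The best possible statement would be 1.3 (a), (b), (c) for all compact Kähler manifolds, with $\varepsilon$ depending only on $n$. We do not prove this. Our $\varepsilon$ depends on $Y$, we need the cone property or the horizontal bound, and we need a rational Kähler class. The last restriction is harmless when $H^{2,0}(X)=0$, because Hodge metrics are then dense.

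## 2. Convexity of the K-energy and the $\alpha$-invariant

We prove 1.5. By scaling, assume that $D=1$ and $\mathrm{Ricci}(\omega)\ge-\kappa\omega$ with $0\le\kappa\le1$. Put
$$V=\int\omega^n,\qquad \mu=\omega^n/V,\qquad \omega_u=\omega+dd^cu,\qquad \mathrm{MA}(u)=\omega_u^n/V.$$
The lower bound for the Green function [BM87, Theorem 3.2] gives $\Lambda=\Lambda(n)$ such that
$$\sup u-\int u\,d\mu\le\Lambda\qquad\text{for all $\omega$-psh }u.\tag{2.1}$$

The energy $E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j}$ satisfies $E(v)\le E(u)+\int(v-u)\mathrm{MA}(u)$. Hence, for bounded $u\le0$,
$$0\le J(u):=E(u)-\int u\,\mathrm{MA}(u)\le-nE(u).\tag{2.2}$$

Let $\mathrm{Ent}(u)$ be the entropy of $\mathrm{MA}(u)$ relative to $\mu$. Then $M=\mathrm{Ent}+\kappa J$ is the K-energy twisted by the semipositive form $\mathrm{Ricci}(\omega)+\kappa\omega$. It is therefore convex along weak geodesics ([BB17], [BDL17, Theorem 1.2]), while $E$ is affine along them.

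Put $\alpha=\alpha(\omega)$. By the definition of $\alpha$, there are arbitrarily large $s$ and $\omega$-psh functions $\psi$ with $\sup\psi=0$ and $\mu\{\psi<-s\}\ge e^{-2\alpha s}$. Choose a smooth probability density $0<f\le2e^{2\alpha s}$ giving mass at least $1/2$ to this open set. By [Yau78] we can solve
$$\mathrm{MA}(u)=f\mu,\qquad\sup u=0.$$
Then $\mathrm{Ent}(u)\le2\alpha s+\log2$. Below, $O(1)$ may depend on $(X,\omega)$ but not on $s$.

We first bound $u$ from below. Solve $\mathrm{MA}(w)=c\,e^{-\alpha u/2}\mu$. We have $\log c=O(1)$, and the density is bounded in $L^{3/2}$. So $\mathrm{osc}\,w=O(1)$ by [Koł98]. At a minimum of $u-w$ we have $\mathrm{MA}(u)\ge\mathrm{MA}(w)$, which gives $u\ge-4s-O(1)$ at that point. Thus $u\ge-5s$ on $X$ for large $s$.

Next we bound $e:=-E(u)$ from below. Put $\lambda=1/2n$ and $v=\lambda\max(\psi,-s)$. Since $\omega_v\ge(1-\lambda)\omega$, the measure $\omega_v^j\wedge\omega^{n-j}/V$ is the sum of $(1-\lambda)^j\mu$ and a positive measure of mass at most $j\lambda$. Hence $E(v)\ge-\Lambda-s/8n$, and
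$$ne\ \ge\ J(u)\ \ge\ E(v)-\int v\,\mathrm{MA}(u)\ \ge\ \frac s{8n}-\Lambda .$$
So $e\ge s/9n^2$ for large $s$.

Let $(u_t)_{0\le t\le1}$ be the weak geodesic from $0$ to $u$. Comparison with subgeodesics gives $\max(u,-5st)\le u_t\le0$, and in particular $\sup u_t=0$. Take $t=2\Lambda/e$, so that $E(u_t)=-2\Lambda$. By (2.1) and (2.2),
$$\Lambda\le\int(-u_t)\,(\mathrm{MA}(u_t)-\mu)\le5st\,\Vert\mathrm{MA}(u_t)-\mu\Vert_{L^1}.$$
The last norm is thus at least $1/90n^2$. Pinsker's inequality and the convexity of $M$ give
$$\frac1{2(90n^2)^2}\le\mathrm{Ent}(u_t)\le M(u_t)\le tM(u)\le\frac{2\Lambda}{e}\,(2\alpha s+\log2+\kappa ne).$$
Letting $s\to\infty$, we obtain $18n^2\alpha+n\kappa\ge\big(4\Lambda(90n^2)^2\big)^{-1}$. This proves 1.5. $\square$

## 3. Splitting in bounded families

All boundaries are effective $\mathbb Q$-divisors. We write $a(v;W,B)$ for the log discrepancy of a divisorial valuation $v$, extended homogeneously to multiples of $v$. A pair is $\delta$-lc if all prime divisors over it have log discrepancy at least $\delta$, where $0<\delta\le1/2$. Degrees are taken with respect to a given very ample divisor $G$. A generic projection shows that $(\deg P)G-P$ is $\mathbb Q$-linearly effective for every effective $P$.

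A *Fano type fibration* is a contraction $f:(W,B)\to W_1$ such that $(W,B)$ is klt, $K_W+B\sim_{\mathbb Q}f^*L$, and $-K_W$ is big over $W_1$. We use three theorems of Birkar, in which the constants depend only on $d=\dim W$, $\delta$ and $r$.

**(B1)** [Bir21, Theorem 1.8]. If $(W,B)$ is $\delta$-lc, $G^d\le r$ and $\deg B\le r$, then $v(P)\le C\deg(P)\,a(v;W,B)$ for all effective $\mathbb Q$-Cartier $P$ and all $v$.

**(B2)** [Bir23, Theorem 1.1]. The generalized pair induced by the canonical bundle formula on the base of a $\delta$-lc Fano type fibration is $\delta_1$-lc.

**(B3)** [Bir24, Theorems 1.2 and 1.3]. Consider the $\delta$-lc Fano type fibrations whose base has a very ample divisor $G_1$ of degree at most $r$, with $G_1-L$ ample. Then $W$, together with the components of $B$ of coefficient at least $1/2$, lies in a bounded family.

From now on we work with sequences, omit the index, and pass to subsequences freely. The words "fixed" and "bounded", the constants $C$ and $\delta$, and the symbol $o(1)$ refer to this index.

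Fix a $\mathbb Q$-factorial canonical projective variety $Y_0$ with $K_{Y_0}\sim_{\mathbb Q}0$, and an ample divisor $H_0$ on it.

**3.1. Definition.** A *bounded model* over $Y_0$ is a sequence of $\mathbb Q$-factorial $\delta$-lc pairs $(W,B)$ of dimension $d$, with contractions $g:W\to Y_0$ and very ample divisors $G$, such that:

- $G^d$ is bounded and $G-g^*H_0$ is nef;
- $K_W+B$ is $\mathbb Q$-linearly equivalent to an effective divisor of degree $o(1)$.

The maps $g$ then form a bounded family. So $\deg B$ is bounded, $K_W$ has bounded Cartier index [Bir19, Lemma 2.24], and $CG-K_W$ is ample. Moreover,
$$C\deg(P)\,G-P\ \text{ is nef for every effective }P.\tag{3.2}$$
To see this, scale so that $\deg P=1$, and write $G-P\sim_{\mathbb Q}P'\ge0$. By (B1), $(W,\tau P')$ is klt for a fixed $\tau>0$. The cone theorem then shows that $K_W+\tau P'+2dG$ is nef, and (3.2) follows.

**3.3. Lemma.** *Let $(W_1,B_1)$ be a bounded model, and let $f:(W,B)\to W_1$ be a $\delta$-lc Fano type fibration with $W$ $\mathbb Q$-factorial. Assume that $K_W+B\sim_{\mathbb Q}f^*P$, with $P$ effective of degree $o(1)$. Then $(W,B)$ is a bounded model, and $f^*$ preserves effective divisors of degree $o(1)$. If $f$ is birational, its exceptional divisor has bounded degree.*

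*Proof.* Add to $B$ one half of the pull-back of a general member of $|2G_1|$. By (3.2), we can apply (B3) with the polarization $2G_1$. We get a very ample $G'$ of bounded degree for which $f^*G_1$ has bounded degree. Take $G=G'+f^*G_1$. The graphs of the maps $f$ are then bounded, and the assertions follow from this and (3.2). $\square$

By [GKP16] and [HP19, Theorem 1.5], we can fix a quasi-étale cover $\widehat Y=T\times Y'\to Y_0$ such that $T$ is abelian, $Y'$ has augmented irregularity zero, and every quasi-étale cover of $\widehat Y$ is étale.

Let $g:W\to Y_0$ be a contraction *without exceptional divisors*, meaning that no divisor is mapped into codimension $2$. We say that $g$ *splits* if its pull-back to $\widehat Y_{\rm reg}$ is a flat bundle.

This is an algebraic condition. It is equivalent to the existence of an integrable complement to the relative tangent sheaf, outside a subset of codimension $2$ in the normalized pull-back of $W$. Such a complement is algebraic by Hartogs' theorem and GAGA. Conversely, it lifts local coordinate fields of $\widehat Y_{\rm reg}$ to commuting vector fields. These extend by normality, and their flows trivialize the proper map $g$.

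**3.4. Proposition.** *Let $g:W\to Y_0$ be a single contraction without exceptional divisors, and let $G$ be very ample on $W$. Assume that for some $\delta>0$ and arbitrarily small rational $\varepsilon>0$, there is a $\delta$-lc pair $(W,B)$ with $K_W+B\sim_{\mathbb Q}\varepsilon G$. Then $g$ splits.*

*Proof.* Put $\mathcal E_k=g_*\mathcal O(kG)$, $r_k=\mathrm{rk}\,\mathcal E_k$ and $c_k=\frac1{kr_k}\det\mathcal E_k$. Call a $\mathbb Q$-divisor *generically free* if some multiple has no base point on the general fiber $F$ of $g$. We claim that
$$G-g^*c_k+\eta\,g^*H_0\ \text{ is generically free for all rational }\eta>0.\tag{3.5}$$

We use Viehweg's fiber product. Put $r=r_k$. Let $Y^\circ\subset Y_{0,\rm reg}$ be an open set, with complement of codimension at least $2$, over which $g$ is flat and $\mathcal E_k$ is locally free. Let $W^r$ be the $r$-fold fiber product over $Y^\circ$, with projections $p_j$. The inclusion $\det\mathcal E_k\subset\mathcal E_k^{\otimes r}$ gives an effective divisor
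$$\Sigma\sim_{\mathbb Q}\sum p_j^*(G-g^*c_k).$$

The pair $(F^r,\sum p_j^*B)$ is $\delta$-lc. By (B1), it stays klt after adding $\tau\Sigma$, for some $\tau>0$ independent of $\varepsilon$. The variety $W^r$ is a local complete intersection in codimension one. On its normalization $U$, let $\Theta$ be the sum of the conductor, of $\sum p_j^*B$ and of $\tau\Sigma$. Then $\Theta$ is effective, it is klt on the general fiber, and
$$K_U+\Theta\sim_{\mathbb Q}\sum p_j^*\big((\varepsilon+\tau)G-\tau g^*c_k\big).$$

The direct images of sufficiently divisible multiples of this divisor are weakly positive on $Y^\circ$. Indeed, [Fuj17, Theorem 1.1], applied to a log resolution with the horizontal positive part of the crepant boundary, gives weakly positive subsheaves of full rank. So $K_U+\Theta+\eta H_0$ is generically free over $Y^\circ$ for all $\eta>0$.

Restrict to the diagonal. The resulting sections extend to $W$, because $g$ has no exceptional divisor. Thus $G-\frac\tau{\tau+\varepsilon}g^*c_k+\eta g^*H_0$ is generically free for all $\eta>0$. Taking $\varepsilon$ small gives (3.5).

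Let $m\ge1$ and take $\varepsilon\ll\eta$. By (3.5) we can write
$$m(G-g^*c_k)+\eta\,g^*H_0\sim_{\mathbb Q}K_W+B',$$
with $B'$ effective and klt on the general fiber. By the positivity of direct images [PT18], $\mathcal E_m$ has a singular hermitian metric whose curvature is at least a smooth representative of $mc_k-\eta H_0$. Taking determinants shows that $c_m-c_k$ is pseudoeffective. By symmetry, all the $c_m$ are numerically equal.

Choose $\ell$ such that $\ell c_1$ is Cartier. The reflexive pull-backs to $\widehat Y$ of the sheaves $\mathcal E_{m\ell}(-m\ell c_1)$ are pseudoeffective and have vanishing first Chern class. By our choice of $\widehat Y$, such sheaves are numerically flat vector bundles ([HP19], [IMZ23]; see [MZ26, §2] for this formulation).

Numerically flat bundles carry flat connections compatible with tensor products and with all morphisms ([Sim92]; see [CCM21, §2]). The relative Proj of their direct sum is therefore a flat bundle. It agrees with the pull-back of $W$ over $Y^\circ$, so $g$ splits. $\square$

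**3.6. Corollary.** *Let $(W,B)$ be a bounded model such that $g$ has no exceptional divisors. After passing to a subsequence, $-K_W$ is pseudoeffective and $g$ splits.*

*Proof.* By Noetherian induction, we may assume that the maps $g$ are members of a family over an irreducible variety $S$, and that every proper closed subset of $S$ contains only finitely many terms of the sequence. After shrinking $S$, we may also assume the following:

- all members are klt and have no exceptional divisors;
- the relative canonical divisor is $\mathbb Q$-Cartier [HX15, Proposition 2.4];
- there is a simultaneous resolution $\rho:V\to W$, with a relatively very ample divisor $H_V$.

Fix an integer $b$ and a family of effective divisors $E$ such that
$$b\rho^*G\sim K_V+(d+1)H_V+\rho^*G+E.$$

Fix a large and divisible $m$. For terms far enough in the sequence, $G-m(K_W+B)$ is nef by (3.2). Nadel vanishing and Castelnuovo–Mumford regularity show that
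$$\mathcal O_V\big(\rho^*(bG-mK_W)-E\big)\otimes\mathcal J(m\rho^*B)$$
is globally generated. By subadditivity, $v(\mathcal J(m\rho^*B))\le m\,v(B)$. So by (B1), the base ideal $\mathfrak b$ of $|bG-mK_W|$ satisfies
$$v(\mathfrak b)\le m\,v(B)+v(E)\le m\,v(B)+C\,a(v;W,B),$$
with $C$ independent of $m$. For $m\ge2C$, a general member $D$ of this linear system thus gives a $\frac\delta2$-lc pair $(W,\frac1mD)$.

The existence of such a $D$ is a constructible condition on $S$. It therefore holds on a dense open set, which depends on $m$. By semicontinuity, $bG-mK_W$ is effective on every member of the family, for all these $m$. Hence $-K_W$ is pseudoeffective.

A very general member satisfies the hypothesis of 3.4 with $\varepsilon=b/m$, so it splits. Splitting is an algebraic condition, and it spreads out from the geometric generic member to a dense open subset of $S$. $\square$

## 4. Proof of the criterion for local constancy

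Suppose that Criterion 1.1 fails. Then there is a sequence $(X,\varphi,A)$ satisfying its hypotheses with $N\to\infty$, no term of which satisfies its conclusion.

A *quotient* of $X$ is a dominant rational map $\psi:X\dashrightarrow Z$ to a normal projective variety, whose general fibers on a resolution are rationally connected. The map $\varphi$ factors through every quotient.

The valuation of a prime divisor $E\subset X$ restricts to $\mathbb C(Z)$ either trivially or as $m_E\,\mathrm{ord}_P$, for a prime divisor $P$ over $Z$. Let $\mathcal D(Z)$ be the set of all $P$ obtained in this way. It depends only on $\mathbb C(Z)$, and it differs from the set of prime divisors of $Z$ by finitely many elements. We call $Z$ *tight* if the two sets are equal.

A *divisor on $\mathcal D(Z)$* is a finite linear combination of its elements. It pulls back to $X$ by $\psi^*P=\sum m_EE$. Let $K$ be the divisor on $\mathcal D(Z)$ of a rational form of top degree. For a $\mathbb Q$-Cartier divisor $M$ and a pair $(Z,\Delta)$, put
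$$M^\flat=\sum_{P\in\mathcal D(Z)}\mathrm{ord}_P(M)\,P,\qquad \Delta^\sharp=\sum_{P\in\mathcal D(Z)}\big(1-a(P;Z,\Delta)\big)P.$$
Thus $(K_Z+\Delta)^\flat=K+\Delta^\sharp$. If $M$ is pseudoeffective, so is $\psi^*M^\flat$.

A divisor $D$ on $\mathcal D(Z)$ is *small* if $cA-\psi^*D$ is pseudoeffective for some $c=o(N)$. We use three facts.

**(4.1)** *The coefficients of a small effective divisor are uniformly $o(1)$.* Indeed, $\alpha(A)\ge N$ bounds them by $c/N$.

**(4.2)** *If $d=\dim Z>\dim Y$, then $\psi^*K$ is not pseudoeffective.* Indeed, $\mathcal O(\psi^*K)\subset\Omega^d_X$. On a general fiber $F$ of the almost holomorphic map $\varphi$, the bundle $\Omega^d_X$ is filtered by sums of bundles $\Omega_F^j$ with $j\ge1$. These have no pseudoeffective invertible subsheaf, by [CDP15, Criterion 1.1].

**(4.3)** *On any finite étale cover of $X$, the class $2^{n-1}A-\det\mathcal S$ is pseudoeffective for every subsheaf $\mathcal S\subset\bigoplus_j\Omega^j$.* Write $A\sim_{\mathbb Q}K_X+\Delta$, with $(X,\Delta)$ log smooth and klt. By [CP19, Theorem 1.3], quotients of tensor powers of the orbifold cotangent bundle have nonnegative degree on movable classes. Its exterior algebra contains the pull-back of $\mathcal S$ and has determinant $2^{n-1}A$. This gives (4.3).

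By a *tight bounded model* we mean a bounded model $(W,B)\to Y_0$ in which $W$ and $Y_0$ are compatible tight quotients of $X$, and $\dim Y_0=\dim Y$. Then $g$ has no exceptional divisors, so 3.6 applies.

**4.4. Lemma.** *If $(W,B)$ is a tight bounded model and $\dim W>\dim Y$, then $-K_W$ is not small.*

*Proof.* Suppose that $-K_W$ is small, and let $L$ be the line bundle $\mathcal O_X(-\psi^*K_W)$. By 3.6, $-K_W$ has a singular metric $h_W$ with semipositive curvature. It induces such a metric $h$ on $L$. Since $L$ is small and $\alpha(A)\ge N$, the multiplier ideal of $h^m$ is trivial for bounded $m$. By Fubini's theorem, this remains true on almost every fiber $F$ of $\varphi$.

Let $I$ be a fixed Cartier index of $K_W$. The polynomial $\chi(F,K_F+mL)$ has degree at most $n$, and its value at $m=0$ is $\pm1$. So there are $2^n+1$ bounded positive multiples $m$ of $I$ for which some $H^q(F,K_F+mL)$ is nonzero.

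Let $F_W$ be the corresponding fiber of $g$. Resolve $F\dashrightarrow F_W$ by $\nu:\widetilde F\to F$ and $\pi:\widetilde F\to F_W$. We have inclusions
$$\nu^*(K_F\otimes L^m)\ \subset\ K_{\widetilde F}\otimes\nu^*L^m\otimes\mathcal I(\nu^*h^m)\ \subset\ K_{\widetilde F}\otimes\nu^*L^m.$$
Their composite is an isomorphism on cohomology, so the middle sheaf has nonzero $H^q$.

That sheaf equals $K_{\widetilde F}\otimes\pi^*\mathcal O(-mK_W)\otimes\mathcal I(\pi^*h_W^m)$, since both consist of the locally $L^2$ meromorphic sections. The hard Lefschetz theorem [DPS01] now gives a nonzero section of $\Omega^j_{\widetilde F}\otimes\pi^*\mathcal O(-mK_W)$, with $j=\dim F-q$. The general fibers of $\pi$ are rationally connected, so this section descends. Therefore
$$V_m:=\bigoplus_jH^0\big(F_{W,\rm reg},\Omega^j(-mK_{F_W})\big)\ne0.$$

Since $g$ splits, the group $\pi_1(\widehat Y_{\rm reg})=\pi_1(T)\times\pi_1(Y'_{\rm reg})$ acts on $V_m$, whose dimension is bounded. The second factor acts through a finite group [GGK19, Theorem I]. By Jordan's theorem, one subgroup of bounded index has an eigenvector in each of our spaces $V_m$.

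Transport these eigenvectors along the flat structure, and regard relative forms as absolute forms by means of the splitting. By tightness, $\psi$ maps the complement of a subset of codimension $2$ of $X$ into $W_{\rm reg}\cap g^{-1}(Y_{0,\rm reg})$. Covers, flat line bundles and sections all extend across that subset. We obtain an étale cover $\widehat X\to X$ of bounded degree, flat line bundles $P_m$, and nonzero sections
$$u_m\in H^0\Big(\widehat X,\ \bigoplus_j\Omega^j\otimes L^m\otimes P_m\Big).$$

The bundle $\bigoplus\Omega^j$ has rank $2^n$, so we can choose a minimal generically dependent family $u_{m_0},\dots,u_{m_k}$. It spans a saturated subsheaf $\mathcal S$ of rank $k\ge1$. The wedge product that omits $u_{m_i}$ defines an effective integral divisor
$$D_i\equiv\det\mathcal S+\Big(\sum_{l\ne i}m_l\Big)L.$$
By (4.3), its image in $X$ is small. So $D_i=0$ by (4.1). Comparing $D_0$ and $D_1$ gives $L\equiv0$, which contradicts (4.2). $\square$

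The next statement is the inductive form of the criterion. The correction term $\Gamma$ accounts for divisors of $X$ which cannot be extracted crepantly over $Z$.

**4.5. Proposition.** *Let $Z$ be a quotient of $X$ all of whose prime divisors belong to $\mathcal D(Z)$. Let $(Z,\Delta)$ be $\delta$-lc, with $K_Z+\Delta$ ample and with $\Delta$ containing an effective ample $\mathbb Q$-divisor. Let $\Gamma\ge0$ be a $\mathbb Q$-divisor on $\mathcal D(Z)$ whose components are exceptional over $Z$. Assume that*
$$\Delta^\sharp+\Gamma\ge0,\qquad K+\Delta^\sharp+\Gamma\ \text{ is small}.$$
*Then, after passing to a subsequence, $Z$ has a birational model $W$ such that $(W,\Delta^\sharp+\Gamma)$ is a tight bounded model over some fixed $Y_0$.*

*Proof.* We argue by induction on $\dim Z$.

*Step 1. The case $\dim Z=\dim Y$.* Here $Z$ is birational to $Y$, and
$$K\sim_{\mathbb Q}\sum_{P\in\mathcal D(Z)}\big(a(P;Y)-1\big)P.$$
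The right-hand side is effective and small, and its denominators are bounded. So it vanishes by (4.1). Since $Y$ is terminal, $\mathcal D(Z)$ consists of all prime divisors of $Y$, except the components of some reduced divisor $\Sigma$.

In particular $Y\dashrightarrow Z$ is a crepant birational contraction. By [BCHM10, Corollary 1.4.3], $Z$ has a tight $\mathbb Q$-factorial crepant model $W$. On $W$, the divisor $D=\Delta^\sharp+\Gamma$ is effective and small.

In case (ii) we have $\Sigma=0$, and we take $Y_0=Y$. Intersecting the pseudoeffective class $cA-\varphi^*D$ with $A^{n-p}\cdot\varphi^*H^{p-1}$ gives
$$D\cdot H^{p-1}\le c\,h(A)\,H^p=o(1).$$

In case (i), let $D_Y$ be the pull-back of $D$ under $Y\dashrightarrow W$. After composing $\varphi$ with a birational automorphism of $Y$, we have
$$D_Y+\Sigma\equiv\sum a_jD_j,\qquad a_j\ge0.$$
By the negativity lemma, every effective $\mathbb R$-divisor in this class contains $\Sigma$. So the components of $\Sigma$ are among the $D_j$, and we may assume that $\Sigma$ is fixed. Then one fixed variety $Y_0$ serves as $W$ for the whole sequence.

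On $Y_0$ we have $D\equiv\sum_{D_j\not\subset\Sigma}a_jD_j$. These coefficients $a_j$ are $o(1)$ by (4.1).

In both cases $\deg D=o(1)$. By (B1) the pair $(Y_0,D)$ is $\frac12$-lc, so it is a tight bounded model.

*Step 2. Going down.* Now let $\dim Z>\dim Y$, and let $\lambda\ge0$ be a parameter. By [BCHM10] there is a $\mathbb Q$-factorial crepant model $(Z^*,\Delta^*)$ which extracts exactly those exceptional $P\in\mathcal D(Z)$ whose coefficients satisfy
$$\Delta^\sharp_P>\lambda\,\Gamma_P .$$
The support of $\Delta^*$ contains the pull-back of an ample divisor, so $\Delta^*$ is big. Put
$$t=\min\{t'\ge0:\ K_{Z^*}+t'\Delta^*\text{ is pseudoeffective}\}<1.$$
In Steps 2 and 3 we assume that $t>0$.

By [BCHM10], $t$ is rational and $(Z^*,t\Delta^*)$ has a good minimal model $(Z',\Theta)$, which is $\delta$-lc. Its ample model is a Fano type fibration $f:Z'\to Z_1$, with
$$K_{Z'}+\Theta\sim_{\mathbb Q}f^*L,\qquad L\text{ ample and effective},\qquad\dim Z_1<\dim Z.$$
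The general fibers of $f$ are rationally connected, so $Z_1$ is a quotient of $X$ by [GHS03]. All its prime divisors belong to $\mathcal D(Z_1)$.

By (B2), the generalized pair on $Z_1$ is $\delta_1$-lc. On a high enough resolution its moduli part is nef [Amb04]. The sum of the moduli part and $L$ is then nef and big, so it has effective representatives with arbitrarily small multiplicities. Choose one, and add a general member of $|L|_{\mathbb Q}$. We get a $\frac{\delta_1}2$-lc pair $(Z_1,\Delta_1)$ with $K_{Z_1}+\Delta_1\sim_{\mathbb Q}3L$.

By the definition of the discriminant,
$$a(w|_{Z_1};Z_1,\Delta_1)\le a(w;Z',\Theta)\tag{4.6}$$
for every divisorial valuation $w$ with nontrivial restriction to $\mathbb C(Z_1)$.

Put $e=\Delta^\sharp+\Gamma-\Theta^\sharp$. Log discrepancies have not decreased from $(Z,\Delta)$ to $(Z',\Theta)$, so $e\ge0$. Moreover,
$$(f^*L)^\flat+e\sim_{\mathbb Q}K+\Delta^\sharp+\Gamma\ \text{ is small},\qquad a(Q;Z',\Theta)\le1+e_Q\quad\text{for }Q\in\mathcal D(Z).\tag{4.7}$$
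In particular, the coefficients of $e$ are $o(1)$.

Let $P\in\mathcal D(Z_1)$ be exceptional over $Z_1$. Consider the divisors $Q\in\mathcal D(Z)$ whose valuation restricts to $m_Q\,\mathrm{ord}_P$. Choose one of them, $Q_P$, for which $e_Q/m_Q$ is minimal, and let $\Gamma_{1,P}$ be that minimum. This defines a divisor $\Gamma_1\ge0$ on $\mathcal D(Z_1)$.

The pull-back of $\Gamma_1$ to $\mathcal D(Z)$ is at most $e$, so $3L^\flat+\Gamma_1$ is small. By (4.6) and (4.7), applied to $Q=Q_P$,
$$a(P;Z_1,\Delta_1)\le\frac{1+e_Q}{m_Q}\le1+\Gamma_{1,P}.$$
Hence $\Delta_1^\sharp+\Gamma_1\ge0$. The induction hypothesis now gives a tight bounded model $(W_1,B_1)$ with $B_1=\Delta_1^\sharp+\Gamma_1$.

*Step 3. Coming back up.* The divisor $L_1=L^\flat+\Gamma_1$ on $W_1$ is effective of degree $o(1)$. For a divisorial valuation $v$ of $\mathbb C(Z_1)$, put $\xi(v)=v(L_1)-v(L)$. Since $L$ is nef, the negativity lemma gives
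$$\xi(v)\ge v(\Gamma_1)\ge0,\qquad a(v;W_1,B_1)\le a(v;Z_1,\Delta_1).$$
By (B1), it follows that
$$\xi(v)\le v(L_1)\le o(1)\,a(v;Z_1,\Delta_1).\tag{4.8}$$

Take a log resolution $V\to Z'$ which contains all the $Q_P$ and admits a morphism $f_1:V\to W_1$. Let $\Theta_V$ be the crepant pull-back of $\Theta$, plus $f_1^*L_1-f^*L$. Then
$$K_V+\Theta_V\sim_{\mathbb Q}f_1^*L_1.$$
By (4.6) and (4.8), all log discrepancies of $(V,\Theta_V)$ are at least $\delta/2$. The coefficients of $\Theta_V$ are nonnegative along the divisors of $Z'$. Along $Q=Q_P$ the coefficient is at least
$$\Theta^\sharp_Q+m_Q\Gamma_{1,P}=\Theta^\sharp_Q+e_Q\ge0.$$

Let $\Xi$ be the sum of the remaining prime divisors of $V$, namely those exceptional over $Z'$ and different from the $Q_P$. Let $R$ be the negative part of $\Theta_V$ plus a very small positive multiple of $\Xi$. Then $(V,\Theta_V+R)$ is klt, its boundary is big over $W_1$, and its log canonical divisor is equivalent to $R$ over $W_1$. By [BCHM10] it has a good minimal model $Z''$ over $W_1$. Only components of $R$ are contracted.

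We claim that all of them are contracted. Consider a rational function on the preimage of an open set of $W_1$, with poles only on $\Xi$. It is constant on the general fiber of $f$, so it comes from $W_1$. It has no poles there, because every prime divisor of $W_1$ is dominated by a divisor outside $\Xi$. Thus $f_{1*}\mathcal O(kR)=\mathcal O_{W_1}$ for all divisible $k$. The image of $R$ in $Z''$ is relatively semiample, so it must be zero.

Let $B''$ be the image of $\Theta_V$ in $Z''$. It is effective, and $(Z'',B'')\to W_1$ is a $\frac\delta2$-lc Fano type fibration. By Lemma 3.3, $(Z'',B'')$ is a bounded model. All its prime divisors lie in $\mathcal D(Z)$.

It remains to extract the missing elements of $\mathcal D(Z)$. By (4.7) there is a rational $\eta=o(1)$ such that $a(Q;Z'',B'')\le1+\eta$ for all $Q\in\mathcal D(Z)$. Let $I$ be a fixed Cartier index of $K_{Z''}$. If $a(Q;Z'')>1$, then $a(Q;Z'')\ge1+1/I$, and so $\mathrm{ord}_QB''\ge1/2I$. In every case,
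$$a\big(Q;Z'',(1+2I\eta)B''\big)\le1.$$

The pair $(Z'',(1+2I\eta)B'')$ is $\frac\delta4$-lc by (B1). So it has a $\mathbb Q$-factorial crepant model $(W,B)$ which extracts exactly the missing elements of $\mathcal D(Z)$. By Lemma 3.3, $(W,B)$ is a tight bounded model. By construction, $B\ge\Theta^\sharp$.

*Step 4. Choice of $\lambda$.* First take $\lambda=0$. Every $P\in\mathcal D(Z)$ then satisfies $a(P;Z^*)\ge1$, so $K\ge(K_{Z^*})^\flat$. Hence $t>0$ by (4.2), and Steps 2 and 3 give a tight bounded model. By Lemma 4.4, the divisor $-K$ on $\mathcal D(Z)$ is not small along any further subsequence.

Now start again with a sequence $\lambda\to\infty$, growing so slowly that $\lambda\Gamma$ is still small. By the choice of $Z^*$,
$$-K=\Delta^\sharp-(K_Z+\Delta)^\flat,\qquad \Delta^\sharp\le(\Delta^*)^\flat+\lambda\Gamma.$$
The divisor $(1-t)(\Delta^*)^\flat$ is small, because $K_{Z^*}+t\Delta^*$ is pseudoeffective. If $1-t$ stayed away from $0$ along a subsequence, then $-K$ would be small. Hence $t\to1$, and Steps 2 and 3 apply again. Let $(W,B)$ be the resulting model.

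We check that $\deg e=o(1)$ on $W$. There are three kinds of components.

- Along a divisor $Q$ of $Z'$, we have $\Theta^\sharp_Q=t\Delta^\sharp_Q$ and $\Gamma_Q\le\Delta^\sharp_Q/\lambda$. So $e_Q\le t^{-1}(1-t+1/\lambda)B_Q$. This part of $e$ is at most $o(1)B$.
- Along the divisors $Q_P$, the divisor $e$ agrees with the pull-back of $\Gamma_1$, which has degree $o(1)$.
- The other components are exceptional over $Z''$. Their total degree is bounded by Lemma 3.3, and their coefficients in $e$ are $o(1)$.

Finally,
$$0\le\Delta^\sharp+\Gamma=\Theta^\sharp+e\le B+e,$$
so $(W,\Delta^\sharp+\Gamma)$ is $\frac\delta8$-lc by (B1). Its log canonical divisor is equivalent to $(f^*L)^\flat+e$. This divisor is effective, and it is at most the pull-back of $L_1$ plus $e$. So it has degree $o(1)$. $\square$

*End of the proof of 1.1.* Apply 4.5 with $Z=X$, $\Gamma=0$, and $\Delta$ a general $\frac12$-lc member of $|A-K_X|_{\mathbb Q}$. We obtain a tight bounded model $W$, which is isomorphic to $X$ in codimension one. By 3.6, $-K_X$ is pseudoeffective and $W\to Y_0$ splits.

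The cover $\widehat Y\to Y_0$ induces a cover $\widehat X\to X$ which is étale in codimension one, hence étale. By Hartogs' theorem, the splitting extends to a decomposition
$$T_{\widehat X}=\mathcal F\oplus\mathcal G$$
into integrable subbundles. Here $\det\mathcal G$ is torsion, and the general leaf of $\mathcal F$ is compact and rationally connected.

By [Hör07, Corollary 2.11], $\mathcal F$ is the relative tangent bundle of a submersion $\widehat X\to S$. By Ehresmann's theorem, $\mathcal G$ makes this submersion a flat bundle. Since $\mathcal G$ is the pull-back of $T_S$, we have $c_1(S)=0$. So some terms of the sequence satisfy the conclusion of 1.1, a contradiction. $\square$

## 5. Proof of the structure theorem

*Proof of 1.3.* Let $N\ge1$ be given by 1.1, and put $\varepsilon=\min(c_n,1)/2N$. Choose a rational $\kappa'>\kappa$ such that $\kappa'\,\mathrm{diam}^2\le2\varepsilon$. In the second case, require also $\kappa'h(\omega)\le2\varepsilon$.

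Put $A=\kappa'[\omega]$. The class $A-K_X$ contains the Kähler form $\kappa'\omega+\mathrm{Ricci}(\omega)$, so it is ample. By 1.5,
$$\alpha(A)=\frac{\alpha(\omega)}{\kappa'}\ge\frac{c_n}{2\varepsilon}\ge N.$$
By Criterion 1.1, $-K_X$ is pseudoeffective, and a finite étale cover of $X$ is a flat bundle with rationally connected fiber $Z$ over a manifold with $c_1=0$.

After a further étale cover, the base is $T\times\prod Y_j\times\prod S_k$, where $T$ is a torus of dimension $q$ [Bea83]. The manifolds $Y_j$, $S_k$ and $Z$ are simply connected. Therefore
$$\widehat X\simeq\big((\mathbb C^q\times Z)/\mathbb Z^{2q}\big)\times\prod Y_j\times\prod S_k .$$
This gives (a), (b) and (c). $\square$

*Proof of 1.4.* As above, $X$ carries ample classes $A$ with $A-K_X$ ample and $\alpha(A)\to\infty$. The rational quotient is not uniruled [GHS03], so it has a good minimal model $Y$. In arbitrary dimension this is the recent result [OAI26, Theorem 11.1]. We use it only here, and it is not needed for the unconditional cases.

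If $K_Y$ were not torsion, a general pluricanonical divisor would pull back to a fixed nonzero effective divisor on $X$. That divisor is small by (4.3), which contradicts (4.1). So $Y$ is $K$-trivial, and 1.3 applies when $Y$ has the cone property.

For the last assertion, note that an étale cover of $Y$ of degree $k$ induces one of $X$, whose diameter is at most $2k$ times larger. Apply 1.3 and Remark 1.2 to that cover. $\square$

## 6. Further remarks

One consequence of 1.3 is a fibration theorem whose Riemannian analogue fails, by [And92].

**6.1. Corollary.** *Under the hypotheses of 1.3, nonzero holomorphic forms on $X$ have no zeros. In particular, the Albanese map of $X$ is a submersion onto a torus of real dimension $b_1(X)$.*

*Proof.* Since $Z$ is rationally connected, every holomorphic form on $\widehat X$ is pulled back from the base of the flat bundle in 1.3 (b). On that base it is parallel for a Ricci flat metric. $\square$

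**6.2. Remark.** Hypotheses (i) and (ii) of 1.1 are used only in Step 1 of 4.5. There they provide a fixed model of the rational quotient on which small effective divisors have degree $o(1)$. We do not know how to obtain such a model for an arbitrary Calabi–Yau variety.
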